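# The sharp stabilization bound for Heegaard splittings of non-Haken 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any two Heegaard splittings of genera $p$ and $q$ of a closed orientable non-Haken 3-manifold have a common stabilization of genus $p+q$. This is optimal for every $p=q\ge2$. In an arbitrary irreducible manifold, the two stabilizations of genus $p+q$ are isotopic unless both are amalgamations along incompressible surfaces. We also construct closed hyperbolic 3-manifolds with two genus $g$ Heegaard surfaces that need $(1-o(1))g$ stabilizations to become isotopic, even as unoriented surfaces.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented 3-manifold. Surfaces are embedded and orientable, and incompressible surfaces are closed and have no sphere components. *Non-Haken* means irreducible and containing no incompressible surface.

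By the Reidemeister–Singer theorem, two Heegaard splittings of $M$, of genera $p$ and $q$, have a common stabilization. The stabilization problem [K, Problem 3.89] asks how large its genus must be. The *oriented* version requires isotopies to respect the order of the two handlebodies, and the *unoriented* version does not.

**Known lower bounds.** Bachman [B1, B2] and Hass–Thompson–Thurston [HTT] disproved the conjecture that one stabilization suffices. The examples of [HTT] have $p=q=g$ and require genus $2g$, but the two splittings differ only in orientation. Bachman announced closed unoriented examples needing $g-3$ stabilizations [B1, Theorem 1], but those in the published version [B2] are shown to need only about $g/2$. The best unoriented lower bound for closed manifolds has been genus $3g/2$, due to Johnson [J2] and Takao [T1].

**Known upper bounds.** Rubinstein and Scharlemann [RS] obtained $5p+8q-9$ for non-Haken manifolds. Johnson's preprint [J3] gives $\frac32p+2q-1$ for all $M$. The bound $p+q$ is conjectured; see [T2, Conjecture 5].

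We prove that incompressible surfaces are the only possible obstruction to this conjecture in irreducible manifolds.

**Theorem A.** *Let $M$ be irreducible, let $\Sigma_1,\Sigma_2$ be Heegaard splittings of genera $p,q$, and let $\Theta_i$ be the stabilization of $\Sigma_i$ of genus $p+q$. Then either $\Theta_1$ and $\Theta_2$ are isotopic as oriented splittings, or each of them is an amalgamation along a (possibly disconnected) incompressible surface.*

**Corollary B.** *If $M$ is non-Haken, any two Heegaard splittings of genera $p$ and $q$ have a common stabilization of genus $p+q$. For each $g\ge2$, the largest number of stabilizations needed to make two oriented genus $g$ splittings of a non-Haken manifold isotopic is exactly $g$.*

For sharpness, Li [L] constructs non-Haken manifolds with genus $g$ splittings of arbitrarily large Hempel distance. By [J1, Theorem 1], a splitting of distance at least $4g$ and its reverse have no common stabilization of genus below $2g$.

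Our second result is an asymptotic form of the theorem announced in [B1].

**Theorem C.** *For arbitrarily large $g$ there is a closed hyperbolic 3-manifold with two genus $g$ Heegaard surfaces such that every unoriented common stabilization has genus at least $2g-7g^{2/3}$.*

We do not prove the bound $p+q$ in the second alternative of Theorem A, so the conjecture remains open for general Haken manifolds.

**Method.** We do not construct the common stabilization directly. Instead we define an invariant that compares two ways of completely compressing a surface of genus at most $p+q$. On Heegaard surfaces, it detects those that stabilize to $\Theta_1$. We then intersect the sublevel sets of two Morse functions. After some compressions, the boundaries of these intersections have genus at most $p+q$, and this two-parameter family forces the invariant to agree on $\Sigma_1$ and $\Sigma_2$.

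The family comes from the graphic of [RS]. Organizing stabilizations by compressions follows Bachman [B3, B4] and Johnson [J3].

## 2. Compressing surfaces

In Sections 2–4, $M$ is irreducible and $\pi=\pi_1(M)\neq1$.

### 2.1. Pieces and cuts

A *piece* is a compact connected oriented surface $F\subset M$, each of whose boundary circles bounds a disk meeting $F$ only in that circle. Innermost circle surgery makes these disks disjoint, and adding them gives a closed surface $\hat F$. Let $\Pi_F\le\pi$ be the image of $\pi_1(F)$. If $\Pi_F\ne1$, the exterior of $F$ is irreducible, so $\hat F$ is unique up to isotopy fixing $F$.

A *cut* of $F$ is a finite set $\mu$ of disjoint simple closed curves in its interior that can be ordered $c_1,\dots,c_r$ with the following property: $c_i$ bounds a disk that meets the component of $F-(c_1\cup\dots\cup c_{i-1})$ containing $c_i$ only in $c_i$. Removing an open neighborhood of $\mu$ leaves a collection of pieces, denoted $F|\mu$. Two facts are immediate.

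* If the curves of two cuts $\lambda,\mu$ are pairwise disjoint or equal, then $\mu$ restricts to a cut of each piece of $F|\lambda$. Conversely, $\lambda$ together with cuts of the pieces of $F|\lambda$ is a cut of $F$.
* The transverse intersection of $F$ with a sphere missing $\partial F$ is a cut. One orders the circles innermost first.

By innermost circle surgery, a cut of $F$ is a cut of $\hat F$. Any cut of $\hat F$ can be isotoped into $F$. Curves inessential in $\hat F$, and repetitions of parallel curves, only split off planar pieces, and we ignore them. The first essential curve of a cut then bounds a compressing disk for $\hat F$.

A cut is *full* if each resulting piece $G$ is planar or has $\hat G$ incompressible. It is *planar* if all the resulting pieces are planar. Every cut extends to a full cut.

Call $F$ *inert* if $\Pi_F$ is trivial or has infinite index in $\pi$. We use the following properties.

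* Pieces cut from an inert piece are inert. Heegaard surfaces are not inert.
* A non-inert closed surface does not lie in a ball, separates $M$, and meets every incompressible surface.
* If $F$ is inert, then $H_3(\Pi_F;\mathbb Z)=0$. Indeed, $\Pi_F$ is trivial or is the group of an open aspherical 3-manifold.

### 2.2. The disk complex

For a closed connected surface $S$ in $M'\subset M$, let $\Gamma(S,M')$ be the following complex. Its vertices are the isotopy classes of essential curves in $S$ that bound compressing disks in $M'$, on either side. Disjoint curves span simplices.

The next lemma is a version of [B4, Corollary 4.4]. We prove it using Bachman's family of surfaces and the device of parallel copies from Hatcher [H].

**Lemma 1.** *Let $S$ be closed, connected and non-inert. Suppose either that $M'=M$ and $S$ is not a Heegaard surface, or that $M'$ is a handlebody containing $S$ in its interior. Then $\Gamma=\Gamma(S,M')$ is nonempty, connected and simply connected.*

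*Proof.* Let $K$ be the union of the characteristic compression bodies [Bo] of $S$ on its two sides in $M'$. Then $S$ is a Heegaard surface of $K$, every compressing disk for $S$ is isotopic into $K$, and $\partial K$ does not compress away from $K$. Under either hypothesis, $\partial K$ is nonempty and compressible in $M'$. So it has a compressing disk in $K$. Let $E_u$, $u\in[0,1]$, be parallel copies of this disk.

Suppose $S'$ is isotopic to $S$ in $K$ and transverse to $E_u$. Then $S'\cap E_u$ contains a curve essential in $S'$. Otherwise we could surger $E_u$ off $S'$ and compress the negative boundary of a compression body. A curve that is innermost on $E_u$ among the essential ones bounds a compressing disk for $S'$. In particular $\Gamma\ne\emptyset$.

Represent an edge loop in $\Gamma$ by disks $D_i\subset K$, $i\in\mathbb Z/r$, with consecutive disks disjoint. Choose isotopies $\iota_i^\tau$, $0\le\tau\le1$, supported near $D_i$, with consecutive supports disjoint. Make $\iota_i^1(D_i)$ so small that it meets $E_u$ only for $u$ in an interval of length less than $1/3$.

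For each $i$, the maps $\iota_i^\tau\iota_{i+1}^{\tau'}$ are parametrized by a square. Glue these squares along their coordinate axes. This gives diffeomorphisms $\iota_x$ of $K$ parametrized by a disk $\Delta$. The boundary $\partial\Delta$ is a union of consecutive arcs $J_i$, with $\iota_x(D_i)=\iota_i^1(D_i)$ for $x\in J_i$.

For each $x\in\Delta$, choose $E_u$ transverse to $\iota_x(S)$ and disjoint from $\iota_x(D_i)$ whenever $x\in J_i$. Choose an innermost essential curve of intersection and pull it back to $S$. This choice persists on a neighborhood of $x$, which we take to meet only those $J_i$ that contain $x$.

Where neighborhoods overlap, the chosen curves are disjoint or equal, because they lie on parallel disks. A partition of unity therefore gives a map $\Delta\to\Gamma$. It sends $J_i$ into the closed star of $[\partial D_i]$, so its boundary is homotopic to the given loop. Hence the loop is null-homotopic.

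For connectedness, apply the same argument to the interval obtained by joining the isotopies that shrink two arbitrary disks. ∎

### 2.3. Levels of a Heegaard surface

A *level* of a Heegaard surface $\Sigma$ is a closed surface $L$, without sphere components, along which $\Sigma$ is an amalgamation [Sch]. Thus $L$ cuts $M$ into two connected manifolds $M_\pm$, each with boundary $L$, and $\Sigma$ is isotopic to the amalgamation of Heegaard splittings of $M_\pm$.

Equivalently, $M_-$ is the union of an initial segment of a handle decomposition of $M$ that yields $\Sigma$ when the handles are reordered by index. The surface $\Sigma$ is a level of itself, and a level of $\Sigma$ is a level of every stabilization of $\Sigma$.

A *descendant* of $\Sigma$ is a surface $\hat G$, where $G$ is a non-planar piece obtained from a cut of $\Sigma$. It arises by repeatedly compressing and selecting one component.

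**Lemma 2.** *Let $\Sigma$ be a Heegaard surface.*

1. *If a descendant of $\Sigma$ is a Heegaard surface, then $\Sigma$ is a (possibly trivial) stabilization of it.*
2. *If a descendant of $\Sigma$ is incompressible, then $\Sigma$ has an incompressible level.*

*Proof.* We first explain how to compress a level; compare [J1]. Suppose an essential curve of a level $L$ bounds a disk in, say, $M_+$. By [CG, Lemma 1.1], it bounds a disk $D\subset M_+$ that meets the Heegaard surface of $M_+$ in one circle and misses a complete disk system of the compression body adjacent to $L$. So $D$ is the core of a 2-handle that can be attached before the 1-handles of $M_+$. The compressed surface $L_D$ therefore bounds an initial union of handles $M_0$.

Let $F$ be a non-sphere component of $L_D$. Let $U$ be the component of $M_0$ adjacent to $F$, and let $M_+'$ be the closure of the component of $M-U$ adjacent to $F$. The complement of $M_+'$ is connected, and its handles can all be attached first. Hence $L'=\partial M_+'$ is a level, with $F\subset L'\subset L_D$. (If $L'$ is disconnected, all its components are nonseparating, so none is a sphere.) If $F$ separates $M$, then $L'=F$.

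By induction and the uniqueness of capping, every non-inert descendant of $\Sigma$ is a level. Heegaard splittings of handlebodies are standard [ST], so an amalgamation along a Heegaard surface is a stabilization of that surface. This proves (1).

For (2), the surfaces in a chain leading to an incompressible descendant all have nontrivial image in $\pi$. Follow the chain until its first member that is nonseparating or incompressible. By the construction above, that member is a component of a level $L$.

If $L$ is compressible, compress it. Some component of the result is still nonseparating or incompressible, and we pass to a level containing that component. The multiset of genera decreases at each step, so we eventually reach an incompressible level. ∎

## 3. An invariant of pairs of full cuts

Put $\mathbb A=H_3(\pi;\mathbb Z)$. The image $[M]\in\mathbb A$ of the fundamental class is nonzero: it generates $\mathbb Z$ if $\pi$ is infinite, and $\mathbb Z/|\pi|$ if $\pi$ is finite.

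A planar cut $\mu$ of $F$ determines a 3-chain in $K(\pi,1)$ bounded by $\hat F$. To obtain it, attach 2-cells along $\mu$ and fill the resulting spheres. For two planar cuts, let $\varepsilon_F(\mu,\mu')\in\mathbb A$ be the class of the difference of these chains.

By asphericity, $\varepsilon_F$ is well defined, and it is additive over the pieces of any cut contained in both $\mu$ and $\mu'$. It comes from $H_3(\Pi_F)$, so it vanishes when $F$ is inert. If $\mu^-,\mu^+$ are complete meridian systems for the two sides of a Heegaard surface $\Sigma$, then

$$\varepsilon_\Sigma(\mu^-,\mu^+)=\pm[M]\ne0. \tag{1}$$

Fix a Heegaard surface $\Theta$ of genus $N$ that has no incompressible level. Call a Heegaard surface of genus at most $N$ *marked* if its genus $N$ stabilization is isotopic to $\Theta$, ignoring orientations. By Lemma 2(2), every full cut of a marked surface is planar.

**Proposition 3.** *For each piece $F$ of genus at most $N$ and full cuts $\mu,\mu'$ of $F$, there is an element $d_F(\mu,\mu')\in\mathbb A$ with the following properties.*

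* **(D1)** *It is invariant under ambient isotopy and under isotopy of the cuts, and $d_F(\mu,\mu')+d_F(\mu',\mu'')=d_F(\mu,\mu'')$.*
* **(D2)** *If a cut $\lambda$ is contained in both $\mu$ and $\mu'$, then*
$$d_F(\mu,\mu')=\sum_{G\in F|\lambda}d_G(\mu\cap G,\mu'\cap G).$$
* **(D3)** *If $F$ is inert, or $\hat F$ is an unmarked Heegaard surface, then $d_F=0$. If $\hat F$ is marked, then $d_F=\varepsilon_F$.*

*Proof.* We use induction on genus. Set $d_F=0$ for inert $F$, which satisfies (D1) and (D2). Otherwise set $d_F=d_{\hat F}$. It remains to treat a closed non-inert surface $S$.

*Case 1: $S$ is not a Heegaard surface.* Let $a$ be a vertex of $\Gamma(S,M)$. The pieces of $S|a$ have smaller genus than $S$. For full cuts $\nu,\nu'$ containing $a$, write $d_a(\nu,\nu')$ for the sum of their invariants over these pieces.

By Lemma 1 there is an edge path $a_0,\dots,a_r$ in $\Gamma(S,M)$ with $a_0\in\mu$ and $a_r\in\mu'$. For $1\le i\le r$, choose a full cut $\mu_i$ containing $a_{i-1}$ and $a_i$. Put $\mu_0=\mu$ and $\mu_{r+1}=\mu'$, and define

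$$d_S(\mu,\mu')=\sum_{i=0}^r d_{a_i}(\mu_i,\mu_{i+1}). \tag{2}$$

If $\nu,\nu'$ both contain vertices $a$ and $b$, then $d_a(\nu,\nu')=d_b(\nu,\nu')$. Indeed, by induction both equal the sum over $S|(a\cup b)$. So (2) does not depend on the choice of the $\mu_i$.

Moving the path across a triangle does not change (2), because one full cut can be chosen to contain all three vertices. Any two choices of $a_0$ are adjacent, and the connecting edge can be assigned the cut $\mu$, so the choice of $a_0$ does not matter. The same holds for $a_r$. Since $\Gamma(S,M)$ is simply connected, (2) is well defined, and (D1) follows.

For (D2), use the constant path at the first essential curve of $\lambda$, and apply induction to the rest of $\lambda$.

*Case 2: $S$ is a Heegaard surface.* Define $d_S$ by (D3). Then (D1) holds. To prove (D2), it suffices to show that every descendant $G$ of smaller genus has $d_G=\varepsilon_G$ if $S$ is marked, and $d_G=0$ if $S$ is unmarked.

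We prove this by induction on the genus of $G$.

* If $G$ is inert, both $d_G$ and $\varepsilon_G$ vanish.
* If $G$ is a Heegaard surface, then by Lemma 2(1) it is marked exactly when $S$ is.
* Otherwise (2) expresses $d_G$ through descendants of smaller genus. When $S$ is marked, $\varepsilon_G$ satisfies the same formula by additivity. ∎

It is convenient to restate this in terms of torsors. Let $\mathcal F$ be a finite collection of pieces, each of genus at most $N$. Define $T(\mathcal F)$ to be the set of pairs $(\mu,x)$, where $\mu$ is a full cut of every piece and $x\in\mathbb A$, modulo

$$(\mu,x)\sim\Big(\mu',\;x+\sum_{F\in\mathcal F}d_F(\mu,\mu')\Big).$$

The group $\mathbb A$ acts freely and transitively on $T(\mathcal F)$, and $T(\emptyset)=\mathbb A$. Write $[\mu]$ for the class of $(\mu,0)$. By Proposition 3, the following operations induce mutually compatible isomorphisms of torsors:

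* isotopy;
* replacing $\mathcal F$ by $\mathcal F|\lambda$ for a cut $\lambda$;
* deleting inert pieces.

Let $V\subset M$ be a handlebody. We speak of *$V$-pieces* and *$V$-cuts* when the surfaces and all the disks in the definitions lie in the interior of $V$. Every $V$-piece has a planar $V$-cut, since a handlebody contains no incompressible surface.

**Lemma 4.** *If $\mu,\mu'$ are planar $V$-cuts of a $V$-piece $F$ of genus at most $N$, then $d_F(\mu,\mu')=0$.*

*Proof.* We may cap $F$ in $V$ and assume it is non-inert. By Lemma 1, there is a path in $\Gamma(\hat F,V)$ from a curve of $\mu$ to a curve of $\mu'$. By (D1) and (D2), formula (2) holds for this path, and we can take every $\mu_i$ to be a planar $V$-cut. Each term vanishes by induction on genus. ∎

Thus a collection $\mathcal F$ of $V$-pieces has a preferred element $\sigma_V\in T(\mathcal F)$. It is preserved by isotopy in $V$, by $V$-cuts, and by deleting inert pieces.

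## 4. Proof of Theorem A

A splitting of genus $r$ becomes isotopic to its reverse after stabilization to genus $2r$ [HTT, J1]. Since $2\min(p,q)\le p+q$, it suffices to prove the unoriented statement. For $S^3$ and lens spaces this follows from [W] and [BO]. So we may assume $p,q\ge2$ and, by the Poincaré conjecture, $\pi\ne1$.

Put $N=p+q$. By symmetry, assume that $\Theta=\Theta_1$ has no incompressible level, and apply Section 3. Then $\Sigma_1$ is marked. We must show that $\Sigma_2$ is marked.

### 4.1. The family of surfaces

Choose a Morse function $f_i$ with middle level $\Sigma_i$. It should have one minimum, one maximum, and distinct critical values ordered by index. Write

$$P_s=f_1^{-1}(s),\qquad Q_t=f_2^{-1}(t),\qquad \varphi=(f_1,f_2):M\to\mathbb R^2.$$

Nonempty regular levels are connected, of genus at most $p$ and $q$ respectively.

After a small perturbation, $\varphi$ is a stable map. Its critical set consists of arcs of definite and indefinite folds and finitely many cusps. The image of this set, the *graphic*, is an embedded curve except for cusps and finitely many transverse double points of fold arcs. After a small generic rotation of $\mathbb R^2$, we may also assume:

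* horizontal and vertical tangencies of the graphic are nondegenerate and do not occur at cusps;
* no double point lies on a critical level of $f_1$ or $f_2$.

For $z=(s,t)$, let

$$X_z=\{f_1\le s,\ f_2\le t\},\qquad S_z=X_z\cap(P_s\cup Q_t).$$

The *singular points* of $S_z$ are its critical points of $f_1$ on $P_s$, its critical points of $f_2$ on $Q_t$, and the critical points of $\varphi$ over $z$. There are finitely many. Away from them, $S_z$ is a surface with a corner along $\varphi^{-1}(z)$, and it varies by isotopy with $z$. We smooth the corner and orient $S_z$ as the boundary of $X_z$.

An *admissible family* on an open set $U\subset\mathbb R^2$ is a continuously varying finite set $\mu(z)$ of circles in $S_z$ satisfying three conditions.

1. Each circle is a component of a regular fiber $\varphi^{-1}(s',t)$ with $s'<s$, or $\varphi^{-1}(s,t')$ with $t'<t$. The number $s'$ or $t'$ is constant for that circle.
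2. Each circle bounds a disk meeting $X_z$ only in its boundary.
3. After removing $\mu(z)$ and the singular points, every component of $S_z$ has genus at most $N$.

Given such a family, choose a disjoint union $B$ of balls containing the singular points in its interior, missing $\mu(z)$, and with boundary transverse to $S_z$. Define

$$T_z=T\big((S_z-\operatorname{int}B)\,|\,\mu(z)\big).$$

This is canonically independent of $B$. Any two choices contain a common smaller choice. One passes from the smaller choice to a larger one by cutting along spheres and deleting the inert pieces inside them. A choice of $B$ remains valid near $z$, so the $T_z$ form a local system of $\mathbb A$-torsors on $U$.

On an overlap, the union of two admissible families is admissible. Cutting along the union identifies the two local systems, and these identifications are compatible on triple overlaps. We therefore obtain a local system $T$ on the open set $\Omega$ of points near which an admissible family exists.

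### 4.2. The genus estimate

**Lemma 5.** *The set $\Omega$ contains every point that is not a double point of the graphic.*

*Proof.* We carry out the construction at an arbitrary point $z_0=(s_0,t_0)$, since we will also need it at double points. Choose $s'<s_0$ and $t'<t_0$, very close to $s_0$ and $t_0$, so that $(s',t_0)$ and $(s_0,t')$ are regular values of $\varphi$.

Let $\mu(z_0)$ consist of:

* the circles of $\varphi^{-1}(s',t_0)$ that bound disks in $Q_{t_0}$ free of critical points of $f_2$;
* the circles of $\varphi^{-1}(s_0,t')$ that bound disks in $P_{s_0}$ free of critical points of $f_1$.

These circles and disks persist for $z$ near $z_0$. Pushing the interiors of the disks into $\{f_2>t\}$ and $\{f_1>s\}$, respectively, verifies condition 2.

It suffices to check condition 3 for generic $z$, because compact subsurfaces missing the singular points persist under perturbation. For such $z$, write $S_z=Q'\cup C\cup P'$, where

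$$Q'=Q_t\cap\{f_1\le s'\},\qquad P'=P_s\cap\{f_2\le t'\},$$

and $C$ is the preimage of the two segments joining $(s',t)$ and $(s,t')$ to $z$.

For a component $E$ of $Q'$ or $P'$, let $\hat\chi(E)$ be $\chi(E)$ plus the number of circles of $\partial E$ in $\mu(z)$. We claim that, for any set of components of $Q'$,

$$\sum\hat\chi(E)\ \ge\ 2-2q. \tag{3}$$

Put $Q^*=Q_t$, with one exception. If $t_0$ is a critical value of index 1 or 2 and $Q_t$ is on its lower-genus side, remove from $Q_t$ the two small disks near the critical point. This can only decrease the numbers $\hat\chi(E)$. In all cases $\chi(Q^*)\ge2-2q$, and a circle of $\partial Q'$ belongs to $\mu(z)$ exactly when it bounds a disk in $Q^*$. On the higher-genus side, this uses that the neck at the critical point is nonseparating.

If $Q^*$ is a sphere, every $\hat\chi(E)$ equals 2. Otherwise, cut $Q^*$ along the circles of $\partial Q'$ not in $\mu(z)$. The resulting components have nonpositive Euler characteristics summing to $\chi(Q^*)$. A component $E$ lying in a disk bounded by a circle of $\mu(z)$ has $\hat\chi(E)=2$. Every other $E$, with its adjacent disks filled in, is one of the components of the cut surface, and different $E$ give different components. This proves (3). The same argument gives the bound $2-2p$ for $P'$.

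Arclength along the two segments is a Morse function on $C$. Its saddles occur where the segments cross the image of the indefinite folds. Let $e$ be their number. Any union of components of $C$ has Euler characteristic at least $-e$. So every piece $R$ of $S_z|\mu(z)$ satisfies

$$2-2\operatorname{genus}(R)=\chi(R)+|\partial R|\ \ge\ (2-2p)+(2-2q)-e. \tag{4}$$

If the image of the indefinite folds is nonempty near $z_0$, there are three possibilities.

* It is one monotone arc, possibly ending at a cusp. It meets each segment at most once, so $e\le2$.
* It is one arc with a nondegenerate horizontal or vertical tangency. Then $e\le3$.
* The point $z_0$ is a double point. There are at most two monotone arcs, so $e\le4$.

If $e\le3$, then (4) gives $\operatorname{genus}(R)\le p+q+\frac12$, and hence $\operatorname{genus}(R)\le N$. ∎

### 4.3. The double points

**Lemma 6.** *Let $z_0$ be a double point of the graphic. Then either $z_0\in\Omega$, or $T$ has a locally constant section on a punctured neighborhood of $z_0$.*

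*Proof.* Keep the notation of Lemma 5. Since $e\le4$, we have $z_0\in\Omega$ whenever the term $2-2p$ in (4) can be improved to $4-2p$. This happens if $P_{s_0}$ has genus less than $p$.

So assume that $P_{s_0}$ has genus $p$. Then a slightly larger sublevel set of $f_1$ is a handlebody $V$.

Identify nearby levels of each $f_i$ by its gradient flow. Choose a regular value $z^+=(s^+,t^+)$ of $\varphi$ in two steps.

* Take $s^+>s_0$ so close to $s_0$ that $P_{s^+}\subset\operatorname{int}V$ and the flow between $P_{s_0}$ and $P_{s^+}$ changes $f_2$ by less than $(t_0-t')/2$.
* Then take $t^+>t_0$ so close to $t_0$ that the flow between $Q_{t_0}$ and $Q_{t^+}$ changes $f_1$ by less than $(s^+-s_0)/2$.

For $z$ near $z_0$, the set $P_{s^+}\cup Q_{t^+}$ is disjoint from $X_z$.

*Case 1: some circle $c$ of $P_{s^+}\cap Q_{t^+}$ is inessential in $Q_{t^+}$ and essential in $P_{s^+}$.* Flow $c$ to $P_s$. By the choice of $s^+$, it misses $P'$. So $P'$ lies in the abstract surface $P^*$ obtained by surgering $P_s$ along $c$. Since $p\ge2$, the surface $P^*$ has no sphere components, and $\chi(P^*)=4-2p$.

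Add to $\mu(z)$ every circle of $\partial P'$ that is inessential in $P^*$. Such a circle lies in the normal closure of $c$ in $\pi_1(P_s)$. After flowing up to $P_{s^+}$, it is therefore null-homotopic in $P_{s^+}\cup Q_{t^+}$. By Dehn's lemma it satisfies condition 2. The proof of (3), applied to $P^*$, now gives the improved term $4-2p$. Hence $z_0\in\Omega$.

*Case 2: every circle of $P_{s^+}\cap Q_{t^+}$ that is inessential in $Q_{t^+}$ is also inessential in $P_{s^+}$.* Cover a small punctured neighborhood of $z_0$ by the admissible families of Lemma 5. We claim that all their circles bound disks that lie in $V$ and have interior disjoint from $X_z$.

This is clear for the circles that bound disks in $P_s$. Let $\gamma$ be one that bounds a disk in $Q_t$, and flow it up to $Q_{t^+}$. By the choice of $t^+$, it stays in $\{f_1<s^+\}$. It then bounds a disk $\Delta\subset Q_{t^+}$. By assumption, the outermost circles of $\Delta\cap P_{s^+}$ bound disks in $P_{s^+}$. Substituting these disks gives a null-homotopy in $V-X_z$, and Dehn's lemma proves the claim.

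Take the balls $B$ inside $V$ as well. All the pieces and cuts defining $T$ on the punctured neighborhood are then $V$-pieces and $V$-cuts. By Lemma 4, $\sigma_V$ is a locally constant section. ∎

### 4.4. Conclusion

Choose $\rho$ with $|f_1|,|f_2|<\rho$. By Lemmas 5 and 6, $T$ has trivial monodromy around the boundary of $[-\rho,\rho]^2$. Along this boundary the empty family is admissible. On the bottom and left sides, and at $(\rho,\rho)$, the surface $S_z$ is empty and $T_z=\mathbb A$.

Transport $0\in\mathbb A$ up the right side, where $S_z=Q_t$. Crossing an index 1 critical point adds the belt circle of the new handle to the cut. So at $\Sigma_2$ we reach $[\mu_2^-]$, where $\mu_2^-$ is a complete meridian system of the lower handlebody.

Similarly, transporting $0$ down from $(\rho,\rho)$ gives $[\mu_2^+]$, where $\mu_2^+$ is a complete meridian system of the upper handlebody. Transport along the whole right side therefore takes $0$ to $d_{\Sigma_2}(\mu_2^-,\mu_2^+)$.

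The same calculation applies to the top side, with $\Sigma_1$ in place of $\Sigma_2$. Since the monodromy is trivial and $\Sigma_1$ is marked, (1) gives

$$d_{\Sigma_2}(\mu_2^-,\mu_2^+)=d_{\Sigma_1}(\mu_1^-,\mu_1^+)=\pm[M]\ne0.$$

By (D3), $\Sigma_2$ is marked. This proves Theorem A. ∎

## 5. Proof of Theorem C

This section is independent of Sections 2–4. As in [B1, J2], we glue complicated blocks along incompressible surfaces. The new feature is that the blocks form a grid on a torus, which one splitting sweeps by rows and the other by columns.

### 5.1. Construction

Fix $n\ge3$ and $k\ge2$, and put $m=n^2-1$ and $N=4k(n-1)$. Consider the directed graph on $\mathbb Z/m$ with *row edges* $v\to v+1$ and *column edges* $v\to v+n$. The edges of each type form one cycle through all the vertices. No two edges have the same pair of endpoints.

Let $Z$ be a closed surface of genus $2k$, and let $\delta$ separate it into two halves of genus $k$. Choose a pseudo-Anosov map acting trivially on homology [Th2]. By [MM], it has a power $\psi$ such that $\delta$ and $\delta'=\psi(\delta)$ are at distance $D\ge3N+6$ in the curve complex.

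Form $Y$ from $Z\times[-1,1]$ by attaching 2-handles along $\delta\times\{-1\}$ and $\delta'\times\{1\}$. It has two incoming boundary surfaces $F^{\mathrm{row}},F^{\mathrm{col}}$ of genus $k$. It has two outgoing ones, identified with these by $\psi$. Both pairs induce the same decomposition

$$H_1(Y)=H_1(Z)=H_1(F^{\mathrm{row}})\oplus H_1(F^{\mathrm{col}}).$$

The surface $Z$ is a Heegaard surface of $Y$ whose only compressing curves are $\delta$ and $\delta'$. It is strongly irreducible, so $Y$ is irreducible with incompressible boundary [CG].

Take a copy $Y_v\supset Z_v$ for each vertex $v$. Glue outgoing to incoming boundary surfaces along the row and column edges. The result $M$ is closed, irreducible and Haken.

Consider the two orderings of the vertices

$$\omega_0=(0,1,2,\dots,m-1),\qquad \omega_1=(0,n,2n,\dots,(m-1)n).$$

Since $n^2\equiv1\pmod m$, multiplication by $n$ exchanges these orderings and exchanges row and column edges. In each ordering exactly $n+1$ edges point backward.

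Each ordering gives a handle decomposition of $M$ in three stages.

1. For each backward edge, build a collar of its gluing surface from a 0-handle, $2k$ 1-handles and a 2-handle.
2. Add the blocks $Y_v$ in order, each by one 1-handle and one 2-handle.
3. Close up each backward edge with another collar, using one 1-handle, $2k$ 2-handles and a 3-handle.

We obtain Heegaard surfaces $\Sigma_0,\Sigma_1$, both of genus

$$g=2k(n+1)+n^2.$$

We will show that every unoriented common stabilization has genus at least $N$.

### 5.2. Two lemmas

The first lemma is a variant of the distance estimates in [STo, J2].

**Lemma 7.** *Let $S\subset M$ be a closed connected surface of genus at most $N$. For each $v$, some surface isotopic to $Z_v$ in $\operatorname{int}Y_v$ meets $S$ transversely, and only in curves that are inessential in that surface.*

*Proof.* Sweep out a slightly smaller copy of $Y_v$ by surfaces $Z_s$, in general position with respect to $S$. Suppose that, for each regular $s$, the set $\mathcal C(s)$ of curves of $S\cap Z_s$ essential in $Z_s$ is nonempty.

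Choose regular values $s_0<\dots<s_r$ separating the tangencies, with $s_0$ and $s_r$ near the two spines. Consecutive sets $\mathcal C(s_i)$ can be realized disjointly in $Z$. The first is disjoint from a copy of $\delta$, and the last from a copy of $\delta'$.

Let $i$ be the last index for which $\mathcal C(s_i)$ contains a curve within distance 1 of $\delta$. Let $j>i$ be the first index for which $\mathcal C(s_j)$ contains a curve within distance 1 of $\delta'$. Consider the slab $Z\times[s_{i+1},s_{j-1}]$. The essential curves at its ends have distance $2$, or at least $D-2$, from $\delta$. For each integer $a$ with $3\le a\le D-3$, some intermediate level contains a curve $\gamma_a$ of $S$ at distance exactly $a$ from $\delta$.

No curve of $\mathcal C(s)$ in the slab bounds a disk in $S$. Such a disk could be surgered into the block, whose boundary is incompressible. Scharlemann's no nesting lemma [S] says that a curve on a strongly irreducible Heegaard surface bounding an embedded disk also bounds one in one of the compression bodies. The curve would then be $\delta$ or $\delta'$, contrary to the choice of $i$ and $j$.

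So the $\gamma_a$ are more than $3N$ disjoint essential curves of $S$. Two of them, $\gamma_a$ and $\gamma_b$, cobound an annulus in $S$. Take the component containing $\gamma_a$ of the intersection of this annulus with the slab. Its boundary curves that are inessential in the annulus are trivial in $Z$. Hence $\gamma_a$ is homotopic in the slab to $\gamma_b$ or to a curve at an end of the slab. Either conclusion contradicts its distance from $\delta$. ∎

In particular, an incompressible torus could be isotoped off all the $Z_v$. The components of their complement have fundamental groups that are free products of genus $k$ surface groups and free groups. So there is no such torus. Also, $\pi_1(M)$ surjects onto a nonabelian free group, so $M$ is not a small Seifert manifold. By Thurston's theorem for Haken manifolds [Th1], $M$ is hyperbolic.

For an ordering $\omega$ of the vertices, let $r(\omega)$ and $c(\omega)$ be the numbers of local minima along the row cycle and the column cycle.

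**Lemma 8.** *Every ordering satisfies $\max(r,c)\ge n-1$.*

*Proof.* The map $(x,y)\mapsto x+ny$ identifies our graph with the square grid on the torus $\mathbb R^2/\Lambda$, where $\Lambda$ is generated by $(n,-1)$ and $(-1,n)$. Every nonzero vector of $\Lambda$ has a coordinate of absolute value at least $n-1$.

Assign generic heights to the vertices in the given order, and extend bilinearly over each square. The result is a topological Morse function with simple saddles and distinct critical values. Some regular level has an essential component, since otherwise the torus would be a sphere. That level is null-homologous, so it has at least two essential components, and these are parallel.

These two components together cross the row cycle or the column cycle at least $2(n-1)$ times. The function is linear on edges, so that cycle has at least $n-1$ local minima. ∎

### 5.3. Orderings from sweepouts

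Let $h:M\to[-\infty,\infty]$ be a sweepout by Heegaard surfaces of genus $N'\le N$, with the spines at $\pm\infty$. We use rational homology.

Call $v$ *low at $t$* if $H_1(\operatorname{int}Y_v\cap\{h<t\})\to H_1(Y_v)$ is onto. Define *high at $t$* in the same way using $\{h>t\}$.

By Lemma 7, each $v$ is low or high at every $t\in\mathbb R$. The two conditions define nonempty open intervals, unbounded above and below respectively. Hence the set of $t$ at which $v$ is both low and high is a nonempty open interval.

Choose distinct numbers $\tau_v$ in these intervals. We say that the resulting ordering of the vertices is *compatible* with $h$.

**Lemma 9.** *If $\omega$ is compatible with $h$, then $N'\ge2k\,(r(\omega)+c(\omega))$.*

*Proof.* The groups $H_1(\{h<t\})$ are identified by inclusion and have dimension $N'$. For each local minimum $v$ of the row cycle, choose $2k$ cycles in $\operatorname{int}Y_v\cap\{h<\tau_v\}$ representing a basis of $H_1(F^{\mathrm{row}})$. Do the same for the column cycle. We show that all these cycles are independent.

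Let $v$ be a row minimum and let $b\in H_1(F^{\mathrm{row}})$. Both $v-1$ and $v+1$ are high at $\tau_v$. So $b$ has representatives in $\{h>\tau_v\}$ inside each of $Y_{v-1}$ and $Y_{v+1}$. These cobound a 2-chain $\beta_b$ in $Y_{v-1}\cup Y_v\cup Y_{v+1}$ that passes through the two row gluing surfaces.

Intersection with $\beta_b$ is a linear functional on $H_1(\{h<\tau_v\})$. On cycles in $Y_v$ it is, up to sign, the intersection pairing of their row component with $b$. It vanishes on the cycles chosen at vertices earlier than $v$, because those lie outside the three blocks. Column minima give corresponding functionals.

The matrix of these functionals on the chosen cycles is block triangular with invertible diagonal blocks. So the cycles are independent. ∎

Now suppose $\Sigma_0$ and $\Sigma_1$ have isotopic stabilizations of genus $N'<N$.

The handle decomposition for $\omega_i$ gives a Morse function having the $Z_v$ as components of regular levels, in the order $\omega_i$. Stabilizing and reordering the handles changes this function only near a 1-complex that meets each $Z_v$ in finitely many points. So the stabilization of $\Sigma_i$ has a product neighborhood whose levels contain the surfaces $Z_v$, minus disks, in the order $\omega_i$. Any sweepout extending this product has $\omega_i$ as a compatible ordering.

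By uniqueness of collars, an ambient isotopy takes the first product neighborhood to the second, level by level, possibly reversing the direction. This gives a path of sweepouts. The first is compatible with $\omega_0$, and the last with $\omega_1$ or its reverse.

A choice of the $\tau_v$ stays valid under small changes of the sweepout. For a fixed sweepout, each $\tau_v$ ranges over an interval. By compactness, we obtain a finite sequence of orderings from $\omega_0$ to $\omega_1$ or its reverse. Each is compatible with a sweepout of genus $N'$, and consecutive orderings differ by an adjacent transposition.

At the start $r=1$, and at the end $r=n$. Consider the first ordering with $r\ge n-1$. Its predecessor has $c\ge n-1$, by Lemma 8. The transposition between them changes $r$, so it exchanges the endpoints of a row edge and leaves $c$ unchanged. Thus $r+c\ge2(n-1)$ for this ordering. Lemma 9 gives $N'\ge4k(n-1)=N$, a contradiction.

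Finally, take $k=n^2$. Then $g=2n^3+3n^2$, and

$$N=4n^3-4n^2=2g-10n^2\ \ge\ 2g-7g^{2/3}.$$

This proves Theorem C. ∎
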